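\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\IC}{\mathbb{C}}\newcommand{\IP}{\mathbb{P}}\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IR}{\mathbb{R}}\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}\newcommand{\cE}{\mathcal{E}}\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}\newcommand{\cN}{\mathcal{N}}\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\tZ}{\widetilde{Z}}
\newcommand{\result}[2]{\begin{equation}\parbox{0.84\textwidth}{\it #2}\label{#1}\end{equation}}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\Huge Flex Lines and the Density\\[4pt] of\\[8pt] Unirational Quartic Fourfolds}\\[0.5in]
{\bf Abstract}
\end{center}
{\small\noindent
We prove that the smooth unirational quartic fourfolds are dense, for the classical topology, in the space of all quartic hypersurfaces of $\IP^5$. In particular, they are not confined to any proper algebraic subset. A general quartic fourfold contains a quartic surface with a triple point, which is rational. The flex lines of the fourfold along this surface form a bundle of quadric surfaces that dominates the fourfold. The bundle is rational whenever a certain class modulo two, on its discriminant double cover $T$, is algebraic. We find that $T$ has geometric genus $70$, that its periods depend on precisely $70$ parameters, and that its monodromy is Zariski dense in an orthogonal group. The Ax--Schanuel theorem then shows that the class becomes algebraic for a dense set of quartics. Whether the general quartic fourfold is unirational remains open.}

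\tableofcontents
\newpage

\begin{flushright}\it
\dots\ the substance of things hoped for,\\ the evidence of things not seen.\\[4pt]
Hebrews 11:1
\end{flushright}

\section{Introduction}
\subsection{Tangent lines to cubics and flex lines to quartics}
Our subject is the unirationality of the smooth complex hypersurfaces
\[
X\,=\,\{F=0\}\,\subset\,\IP^5~,\qquad \deg F=4~.
\]
The forms $F$ make up a vector space $\cQ$ of dimension $126$. We ask for which of them there is a dominant rational map $\IP^4\dashrightarrow X$.

For cubics the answer is classical. A line tangent to a cubic at a point $x$ meets it in one further point. On letting $x$ run along a line contained in the cubic, one obtains a rational family of tangent lines, and their residual points fill out the hypersurface. For a quartic one must use the \emph{flex lines}, those that have contact of order at least three at $x$. The flex lines at $x$ form a quadric, and a family of quadrics over a rational base need not be rational. This is the source of the difficulty.

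In high dimension the difficulty can be overcome. Morin~\cite{Morin} showed in 1936 that the general quartic of dimension at least six is unirational. He later reached dimension five, and a modern account of this is~\cite{ConteMurre}. Harris, Mazur and Pandharipande~\cite{HMP} treat all smooth hypersurfaces whose dimension is large compared with their degree. In dimensions three and four only special quartics have been parametrized. The first smooth threefolds are due to Segre~\cite{Segre}, and the present position for threefolds is described in~\cite{MassarentiFano}. For fourfolds there are the quartics that contain a plane, studied by Predonzan and more recently by Massarenti~\cite{Massarenti}, which have codimension six in~$\cQ$. Further examples are given by Marchisio~\cite{Marchisio}; see also~\cite{Zak}. On the other side, Totaro~\cite{Totaro} has shown that the very general quartic fourfold is not stably rational.

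So far as we know, the examples in the literature make up finitely many families of positive codimension. This leaves the question of whether all the unirational quartic fourfolds lie in some proper algebraic subset of $\cQ$. We shall show that they do not.
\result{main}{{\bf Theorem.} The forms that define smooth unirational quartic fourfolds are dense in $\cQ$ for the classical topology, and so also for the Zariski topology.}

\subsection{Segre's method and the monoid}
Segre's method~\cite{Segre} is to find a rational surface $Z\subset X$ along which a flex line can be chosen rationally. The flex lines at the points of $Z$ then form a rational variety, which maps to $X$ by the residual point. We take for $Z$ a \emph{monoid}, that is, a quartic surface with a triple point. The general quartic fourfold has such a surface among its linear sections.

For a fourfold, the flex lines at a point form a quadric surface. The two rulings of these quadrics define a double cover $T$ of the resolved monoid, and a class $\alpha\in H^2(T,\IZ/2\IZ)$. A flex line can be chosen rationally as soon as $\alpha$ is the reduction of a divisor class. The number of conditions for a given integral class to be a divisor class is the geometric genus $p_g(T)$. We shall find that
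\begin{equation}
p_g(T)~=~70~=~\text{the number of parameters on which $T$ depends}~.
\label{seventy}\end{equation}
There are thus just enough parameters, and most of our work goes into showing that none of them is lost.

\subsection{Noether--Lefschetz loci}
The idea of producing sections of quadric surface bundles from Hodge classes is due to Hassett~\cite{Hassett}. It was used by Hassett, Pirutka and Tschinkel~\cite{HPT}, and then by Paulsen~\cite{Paulsen}, to show that the rational members are dense in certain complete families of such bundles over $\IP^2$. These authors verify the infinitesimal density criterion of Green and Voisin (see~\cite{CHM} and \cite[\S5.3]{Voisin}) by calculating in a Jacobian ring.

Our bundles are of a special kind, since they are defined by Hessian matrices, and we do not attempt such a calculation. We use instead the Ax--Schanuel theorem of Bakker and Tsimerman~\cite{BT}. That this theorem reduces the density of Hodge loci to a count of dimensions, when the monodromy is large, was shown by Eterovi\'c and Scanlon~\cite{ES} and by Khelifa and Urbanik~\cite{KU}, following Baldi, Klingler and Ullmo~\cite{BKU}. We go through the argument in our case because we need to prescribe the Hodge class modulo two.

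\subsection{Plan of the paper}
In \S\ref{flex} we bring $F$ to a normal form that displays the monoid, and show that the flex lines along the monoid dominate $X$. The surface $T$ and the class $\alpha$ are the subject of \S\ref{cover}. In \S\ref{periods} we count the parameters in the periods of $T$ and determine the monodromy. The members of the family for which $\alpha$ is algebraic are found in \S\ref{special}, where the proof of \eqref{main} is completed. Three elementary verifications are collected in the Appendix.

\subsection{Algebraic coefficients and the general quartic}
The smooth quartics that can be parametrized by forms of a given degree $k$ make up a constructible set $\cQ_k\subset\cQ$, which is defined over $\IQ$. The points with algebraic coordinates are dense in each $\cQ_k$. So \eqref{main} remains true if we admit only forms with algebraic coefficients.

We do not prove that the general quartic fourfold is unirational, since we have no bound on $k$. What \eqref{main} does is to leave only two possibilities. Either one of the $\cQ_k$ contains a nonempty Zariski open set, or the unirational and the non-unirational quartic fourfolds are both dense in $\cQ$.

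\section{The family of flex lines}\label{flex}
\subsection{A normal form}\label{normalform}
We take coordinates $(x_0,x_1,x_2,x_3,y_1,y_2)$ on $\IC^6=U\oplus\IC^2$, where $U$ is the subspace $y=0$. We write $e_0,\ldots,e_3$ for the basis of $U$ and $p$ for the point $[e_0]$. Let $\cN\subset\cQ$ be the linear space of the forms
\begin{equation}
F~=~M(x)+y_1A_1(x)+y_2A_2(x)+\frac12\sum_{i,j}B_{ij}(x)\,y_iy_j+R(x,y)~,
\label{F}\end{equation}
in which $B$ is symmetric, every term of $R$ has degree at least three in $y$, and
\[
M~=~x_0\,f_3(x_1,x_2,x_3)+f_4(x_1,x_2,x_3)~.
\]
The only restriction is that the ten monomials $x_0^2x_ix_j$, $0\le i\le j\le 3$, are absent.

Consider the map $GL(6)\times\cN\to\cQ$ given by linear substitution, and its differential at the identity and the form
\[
F~=~x_0\,(x_2^3+x_3^3+x_1x_2x_3)+y_1\,x_0^3+y_2\,x_0^2x_1~.
\]
The image of the differential contains $\cN$ and the products of the partial derivatives of $F$ with linear forms. The $y$-derivatives give us $x_0^3x_j$ and $x_0^2x_1x_j$. Modulo these and $\cN$, the forms $x_0\,\partial F/\partial x_i$, for $i=1,2,3$, are $x_0^2x_2x_3$, $3x_0^2x_2^2$ and $3x_0^2x_3^2$. All ten monomials occur, so the differential is surjective and
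\result{dominant}{the map $GL(6)\times\cN\to\cQ$ is dominant.}
In particular the general member of $\cN$ is smooth.

The triple $s=(M,A,B)$ is a point of $\IC^{95}$. On these triples acts the group $G\subset GL(6)$ that preserves the flag $\IC e_0\subset U$. The dimensions are recorded in Table~\ref{count}.

\begin{table}[ht]
\centering\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|c||c|c|c||c|}\hline
$M$ & $A$ & $B$ & $s$ & $G$ & $s$ modulo $G$ & $R$\\ \hline\hline
$25$ & $40$ & $30$ & $95$ & $25$ & $70$ & $21$\\ \hline
\end{tabular}
\caption{\it The count of parameters. The flex lines along the monoid do not depend on $R$.}
\label{count}
\end{table}

\subsection{The monoid and its resolution}
Let $Z\subset\IP(U)$ be the surface $M=0$, and set $Z^\circ=Z\setminus\{p\}$. We suppose that
\begin{itemize}
\item[(i)] the plane cubic $f_3=0$ is smooth and meets the quartic $f_4=0$ transversally.
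\end{itemize}
Then $Z^\circ$ is smooth. Projection from $p$ identifies the blow up $\tZ\subset\IP^3\times\IP^2$ of $Z$ at $p$ with the plane blown up in the twelve points $f_3=f_4=0$. The exceptional curve $C$ over $p$ is the strict transform of the cubic. If $H$ and $\ell$ denote the hyperplane classes of $\IP^3$ and $\IP^2$, and $K$ is the canonical class of $\tZ$, we have
\begin{equation}
H=C+\ell~,\qquad K=-C~,\qquad H^2=4~,\qquad H\cdot C=0~,\qquad C^2=-3~.
\label{classes}\end{equation}
The classes $aH+b\ell$, with $a$ and $b$ positive integers, are very ample.

\subsection{The Hessian along the monoid}\label{hessian}
At a point $x$ of $U$, the matrix of second derivatives of $F$ is
\begin{equation}
\Phi(x)~=~\begin{pmatrix} M_{xx} & A_x\\[2pt] A_x^T & B\end{pmatrix},
\label{Phi}\end{equation}
where $M_{xx}$ is the Hessian matrix of $M$ and $A_x$ is the $4\times2$ matrix $(\partial A_k/\partial x_i)$. We write the vectors on which $\Phi$ acts as $u=(v,w)$, with $v\in U$ and $w\in\IC^2$. Our second assumption is that
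\begin{itemize}
\item[(ii)] $\det M_{xx}$ does not vanish identically on $Z$, and for $x\in Z^\circ$ there is no $v\neq0$ with $M_{xx}v=0$ and $A_x^Tv=0$.
\end{itemize}
Thus, over $Z^\circ$, the $4\times6$ matrix $(M_{xx},A_x)$ has rank four, and every nonzero vector in the kernel of $\Phi$ has $w\ne0$.

The block $M_{xx}$ vanishes at $p$, so that $\Phi$ is very degenerate along $C$. To remedy this we pass to the subsheaf
\[
\cE~=~\cO^{\,4}\oplus\cO(-C)^2~\subset~\cO^{\,6}
\]
on $\tZ$. The restriction of $\Phi$ to $\cE$ is divisible by the equation of $C$. The quotient is a symmetric form $\Psi$ on $\cE$ with values in $\cO(2H-C)$. Near $C$ we may write $x=(1,t\xi_1,t\xi_2,t\xi_3)$, with $t$ a local equation for $C$, and then
\begin{equation}
\Psi~=~\begin{pmatrix} M_{xx}/t & A_x\\[2pt] A_x^T & tB\end{pmatrix},\qquad
\frac{M_{xx}}{t}\bigg|_{t=0}~=~\begin{pmatrix}0&0\\[2pt] 0& \partial^2 f_3(\xi)\end{pmatrix}.
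\label{Psi}\end{equation}
The curve $\det\Psi=0$ will be called $\Delta$. Its class is
\begin{equation}
\Delta~=~6(2H-C)+4C~=~2L~,\qquad\text{where}\qquad L~=~6H-C~=~5H+\ell~.
\label{L}\end{equation}
The restriction of $\Psi$ to $C$ does not involve $B$, and we require that
\begin{itemize}
\item[(iii)] the restriction of $\det\Psi$ to $C$ is nonzero and has only simple zeros.
\end{itemize}
On $C$ the first row of $\Psi$ is $\big(0,0,0,0,3A_1(p),3A_2(p)\big)$, so (iii) implies that $A(p)\ne0$.

The last two conditions involve $B$ as well. We write $F(\cdot,\cdot,\cdot,\cdot)$ for the symmetric multilinear form associated to $F$. Its values do not depend on $R$ when two of the arguments lie in $U$. The conditions are that
\begin{itemize}
\item[(iv)] the curve $\Delta$ is smooth, so that $\Psi$ has corank at most one everywhere;
\item[(v)] the only linear maps $j:U\to\IC^6$ such that $F(a,b,jc,u)=F(a,c,jb,u)$, for all $a,b,c\in U$ and $u\in\IC^6$, are the multiples of the inclusion.
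\end{itemize}
All five conditions hold for general $s$. This is clear for (i). It is checked in \S\ref{appgeneral} for (ii) and (iii), in \S\ref{varyB} for (iv), and in \S\ref{appsym} for (v). We fix a nonempty Zariski open set $S\subset\IC^{95}$ on which they hold.

\subsection{The residual point}\label{residual}
Let $s\in S$ and $x\in Z^\circ$. We have
\[
F(x+\tau u)~=~\tau\,dF_x(u)+\tfrac12\tau^2\,u^T\Phi(x)u+\tau^3\,dF_u(x)+\tau^4F(u)~.
\]
By Euler's identity, $\Phi(x)x=3\,dF_x$ and $x^T\Phi(x)x=0$. The flex lines at $x$ are therefore the points of the quadric that $\Phi(x)$ defines in $\IP(x^\perp/x)\cong\IP^3$. By (iv) these quadrics have rank at least three, so together they form an irreducible fourfold $Y_s\to Z^\circ$. A flex line that does not lie in $X$ meets $X$ in the residual point
\begin{equation}
F(u)\,x-dF_u(x)\,u~.
\label{respoint}\end{equation}

We first bound the locus in $Y_s$ of the lines that do lie in $X$. The lines with $w=0$ are flex lines of $Z$. These form a proper closed subset of the threefold of tangent lines to $Z^\circ$, since otherwise $M_{xx}$ would vanish on a three dimensional space at each point, contrary to (ii). For a line with $w\ne0$, write $R=\sum_i x_i\,r_i(y)+r(y)$, so that
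\[
R(x+\tau u)~=~\tau^3\sum_i x_i\,r_i(w)+\tau^4\Big(\sum_i v_i\,r_i(w)+r(w)\Big)~.
\]
We see that to contain the line imposes two independent linear conditions on $R$. So, for general $R$, the locus in question has dimension at most two, and the lines of $X$ that meet $Z^\circ$ sweep out at most a threefold.

Suppose that $X$ is smooth. Choose a point $q\in X$ that lies on none of these lines, nor in $\IP(U)$, nor in the tangent hyperplane at $p$. The two equations
\[
dF_x(q)=0~,\qquad q^T\Phi(x)\,q=0
\]
have a common solution $x$ on the projective surface $Z$, and the first of them shows that $x\neq p$. The line joining $x$ to $q$ is a flex line at $x$. It does not lie in $X$, so $q$ is its residual point. We conclude that
\result{dominates}{for $s\in S$, and $R$ in a nonempty Zariski open set depending on $s$, the map $Y_s\dashrightarrow X$ given by \eqref{respoint} is dominant whenever $X$ is smooth.}
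It remains to find many $s$ for which $Y_s$ is rational.

\section{The double cover $T$}\label{cover}
\subsection{The singular members, as $B$ varies}\label{varyB}
In this subsection we fix $M$ and $A$, subject to (i), (ii) and (iii), and let $B$ range over all of $\IC^{30}$. It is convenient to work with the sixfold
\[
W_B~=~\{\Psi=0\}~\subset~\IP(\cE)~,
\]
where $\IP(\cE)$ is the bundle of lines in $\cE$, since the equation of $W_B$ is of the first degree in $B$.

Near a point of $\tZ$ where $\Psi$ has corank one, the form can be brought to the shape $\mathrm{diag}(1,1,1,1,1,\delta)$, with $\delta$ an equation for $\Delta$. Around the vertex of the fibre, $W_B$ is then given by
\begin{equation}
z_1^2+\dots+z_5^2+\delta~=~0~.
\label{local}\end{equation}
So $\Delta$ is singular at a point if and only if either $W_B$ is singular above that point or the corank there is at least two. By (iii), neither of these happens on $C$, whatever the value of~$B$.

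Over $Z^\circ$, the kernels $P_x$ of the matrices $(M_{xx},A_x)$ form a vector bundle $P$ of rank two, which is independent of $B$. A point $(x,[u])$ is singular on $W_B$ precisely when
\begin{equation}
u\in P_x~,\qquad B(x)\,w=-A_x^T\,v~,\qquad d\big(u^T\Phi\,u\big)\big|_{T_xZ}=0~,
\label{sing}\end{equation}
where $u$ is held constant in the differentiation. By (ii) these equations force $w\neq0$. For given $x$ and $u\in P_x$ with $w\ne0$, they impose four independent linear conditions on $B$, because the value and first derivatives of a quadric along $Z$ at $x$ can be prescribed at will. So the variety $\Sigma$ of solutions $(x,[u],B)$ of \eqref{sing} is an affine bundle of rank $26$ over an open subset of the threefold $\IP(P)$. It is smooth and irreducible, of dimension $29$.

If the corank at $x$ is at least two, then $\ker\Phi(x)=P_x$, and by (ii) the map $u\mapsto w$ is an isomorphism from $P_x$ to $\IC^2$. The second equation of \eqref{sing} then determines the whole of the matrix $B(x)$. This is three conditions for each point of a surface, so the $B$ for which it happens also form a set of dimension at most $29$. Hence (iv) holds for general $B$.

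We shall need to know the singularity that corresponds to a general point of $\Sigma$. The equations \eqref{sing} leave one parameter in $B(x)$ free, so the corank is in general one. Now choose a linear form $\eta$ on $\IC^2$ with $\eta(w)=1$, and add to $B$ a term $b\,\eta\eta^T$, where $b$ is a quadric that is singular at $x$. This preserves \eqref{sing}. Since the adjugate of $\Phi(x)$ is a nonzero multiple of $uu^T$, it adds a fixed nonzero multiple of $b$ to the quadratic terms of $\det\Phi$ at $x$. These terms can therefore be made nondegenerate on $T_xZ$, and by \eqref{local} the singularity is then an ordinary double point.

In particular the map $\Sigma\to\IC^{30}$ is generically finite. Its image $\cD$, which is the set of $B$ for which $W_B$ is singular, is thus an irreducible hypersurface. For general $B\in\cD$, all the points of $\Sigma$ over $B$ are of the kind just described, and at each of them the tangent space of $\Sigma$ maps onto that of $\cD$. On differentiating the relation $u^T\Phi u=0$ along $\Sigma$ we find
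\begin{equation}
T_B\cD~=~\{\,\dot B~:~w^T\dot B(x)\,w=0\,\}~.
\label{tangent}\end{equation}
This hyperplane determines $x$, and so also the kernel $[u]$. The singular point is therefore unique. We see also from \eqref{tangent} that the total space of the family over a disc transverse to $\cD$ is smooth. To summarize:
\result{lefschetz}{the singular $W_B$ are parametrized by an irreducible hypersurface $\cD\subset\IC^{30}$. A small disc transverse to $\cD$ at a general point carries a Lefschetz degeneration with a single ordinary double point.}

\subsection{The geometric genus}
For $s\in S$ let $\pi:T_s\to\tZ$ be the double cover
\[
z^2~=~\det\Psi~,
\]
with $z$ in the total space of $\cO(L)$. The $T_s$ form a smooth projective family over $S$, and we often omit the subscript. The canonical class of $T$ is the pullback of the very ample class
\[
N~=~K+L~=~6H-2C~=~4H+2\ell~,
\]
and $H^0(K_T)=H^0(\tZ,N)$. The Riemann--Roch theorem, with Kodaira vanishing and \eqref{classes}, gives
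\begin{equation}
p_g(T)~=~1+\tfrac12\,(6H-C)(6H-2C)~=~1+\tfrac12\,(144-6)~=~70~.
\label{pg}\end{equation}
We show in \S\ref{apph1} that $H^1(T,\IZ/2\IZ)=0$. So $b_1(T)=0$, and the group $H^3(T,\IZ)\cong H_1(T,\IZ)$ has no $2$-torsion. It follows that every class in $H^2(T,\IZ/2\IZ)$ is the reduction of an integral class.

\subsection{The rulings and the class $\alpha$}
The tautological line bundle $\cO(-H)\subset\cO^{\,4}\subset\cE$, spanned by $x$, is isotropic for $\Psi$. It lies nowhere in the kernel of $\Psi$, because $Z^\circ$ is smooth and $A(p)\ne0$. The form induced on $x^\perp/x$ therefore extends $Y_s$ to a quadric surface bundle over all of $\tZ$. Its fibres are smooth away from the smooth curve $\Delta$, and have rank three along $\Delta$.

In this situation the lines in the fibres form a smooth $\IP^1$-bundle over the double cover branched along $\Delta$, see~\cite[\S3]{HVV}. This double cover is $T$, since $\tZ$ is simply connected. Let
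\[
\alpha_s~\in~H^2(T_s,\IZ/2\IZ)
\]
be the obstruction to lifting the structure group of the $\IP^1$-bundle from $PGL(2)$ to $SL(2)$. It is a topological invariant, so it is locally constant as $s$ varies.

The image of $\alpha_s$ in $H^2(T,\cO^*)$ is the Brauer class of the bundle. If $\alpha_s$ is the reduction of the Chern class of a line bundle, this image vanishes, by the Kummer sequence. The $\IP^1$-bundle is then the projectivization of a vector bundle, which is algebraic by GAGA, and so it has a rational section. This means that the generic quadric of $Y_s$ contains a line defined over the quadratic extension $\IC(T)$ of $\IC(Z)$. The conjugate line belongs to the other ruling, and the two lines meet in a point defined over $\IC(Z)$. A smooth quadric with a rational point is rational, and $Z$ is a rational surface. Taking account of the Lefschetz $(1,1)$ theorem, we have shown that
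\result{criterion}{if $\alpha_s$ is the reduction of an integral class of type $(1,1)$ on $T_s$, then $Y_s$ is rational.}

\section{The periods of $T$}\label{periods}
Over a ball in $S$ we may identify the groups $H^2(T_s,\IZ)$ with one another. The local period map sends $s$ to the subspace $H^{2,0}(T_s)\subset H^2(T,\IC)$. Its fibres contain the orbits of $G$, and our first task is to show that they are no larger in dimension.

\subsection{From the periods to the branch curve}\label{torelli}
First order deformations of the pair $(\tZ,\Delta)$ are classified by $H^1(\Theta)$, where $\Theta$ is the sheaf of vector fields on $\tZ$ that are tangent to $\Delta$. This sheaf is the invariant part of the direct image of the tangent sheaf of $T$. By Griffiths' formula, the derivative of the period map in the direction of a class $\kappa\in H^1(\Theta)$ is the multiplication
\[
H^0(N)\longrightarrow H^1\big(\Theta(N)\big)\subset H^1(T,\Omega^1_T)~,\qquad \sigma\longmapsto\sigma\kappa~.
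\]
To see that this determines $\kappa$ we use a Koszul argument of the kind introduced by Lieberman, Peters and Wilsker~\cite{LPW}. Two general sections $\sigma_1,\sigma_2$ of $N$ vanish together on a finite scheme, with ideal $\mathcal I$, and give an exact sequence
\[
0\longrightarrow\Theta\longrightarrow\Theta(N)^2\longrightarrow\mathcal I\otimes\Theta(2N)\longrightarrow0~.
\]
Now $\Theta$ is dual to the rank two bundle $\Omega^1(\log\Delta)$, whose determinant is $K+\Delta$, while $2N=2K+\Delta$. Hence
\[
\Theta(2N)~\cong~\Omega^1(\log\Delta)\otimes\cO(-C)~\subset~\Omega^1(\log\Delta)~.
\]
The last sheaf has no nonzero sections. Indeed $\Delta$ is connected, being ample, and its cohomology class is nonzero, so the residue of a section must vanish; and $\tZ$ has no holomorphic one-forms. It follows that $\sigma_1\kappa=\sigma_2\kappa=0$ implies $\kappa=0$.

Let $\Lambda$ be a connected complex manifold contained in a fibre of the local period map. We have just seen that the Kodaira--Spencer map of the family of pairs $(\tZ,\Delta)$ vanishes at every point of $\Lambda$. Replace $\Lambda$ by a small open subset on which the dimensions $h^i(\Theta)$ are constant. The coordinate vector fields of $\Lambda$ then lift to vector fields on the total space that are tangent to the family of curves $\Delta$, and their flows trivialize the family of pairs. So all the pairs $(\tZ_s,\Delta_s)$, for $s\in\Lambda$, are isomorphic, by isomorphisms that preserve the class $H$.

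\subsection{From the branch curve to the quartic}
An isomorphism that preserves $H$ is induced by a linear transformation of $U$. This fixes $p$, which is the only singular point of the monoid. After acting on each $s\in\Lambda$ with a suitable element of $G$, we may therefore suppose that they all have the same $M$ and the same $\Delta$. Note that the conditions (i)--(v) are invariant under $G$.

We recover the matrix $\Phi$ from its cokernel, as one does for symmetric determinantal representations of plane curves~\cite{Beauville}. There is an exact sequence
\begin{equation}
0\longrightarrow\cE(C-2H)\stackrel{\Psi}{\longrightarrow}\cE^*\longrightarrow\theta\longrightarrow0~,
\label{theta}\end{equation}
with $\theta$ a line bundle on $\Delta$. The kernel of the form $\Psi$ along $\Delta$ is $\theta^{-1}$. The derivative of $\Psi$ normal to $\Delta$ does not vanish on this kernel, since $\Delta$ is smooth, and so
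\[
\theta^{\otimes2}~\cong~\cO_\Delta(\Delta-2H+C)~.
\]
For given $M$ and $\Delta$ there are thus only finitely many possibilities for $\theta$.

The first term of \eqref{theta} is $\cO(-H-\ell)^4\oplus\cO(-2H)^2$. Its $H^0$ and $H^1$ vanish, because $H+\ell$ and $2H$ are nef and big. Since $h^0(\cO(C))=1$, we find
\[
H^0(\theta)~=~H^0(\cE^*)~=~H^0\big(\cO^{\,4}\oplus\cO(C)^2\big)~=~\IC^6~.
\]
Consider the relations among these six sections whose coefficients are quadrics. The space $\IC^6\otimes H^0(2H)$ injects into $H^0(\cE^*(2H))$. So, by \eqref{theta}, every relation comes from
\[
H^0\big(\cE(C)\big)~=~H^0\big(\cO(C)^4\oplus\cO^{\,2}\big)~=~\IC^6~,
\]
and the image of $u\in\IC^6$ is the column of quadrics $\Phi u$. The relations are therefore precisely the linear combinations of the six columns of $\Phi$. No quadric contains $Z$, so if $s$ and $s'$ give isomorphic bundles $\theta$ we have
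\[
\Phi'~=~g_1\,\Phi\,g_2
\]
identically on $U$, for certain constant matrices $g_1,g_2\in GL(6)$.

Put $J=(g_2^T)^{-1}g_1$. The symmetry of $\Phi'$ says that $J\Phi=\Phi J^T$. Choose a square root $J_1$ of $J$ that is a polynomial in $J$. Then $J\Phi=J_1\Phi J_1^T$, and with $g=J_1^Tg_2$ we have $\Phi'=g^T\Phi\,g$. In terms of the multilinear forms this reads
\[
F'(a,b,u,u')~=~F(a,b,gu,gu')~,\qquad a,b\in U~,\quad u,u'\in\IC^6~.
\]
For $u=c\in U$ the left hand side is symmetric in $b$ and $c$. By (v), the restriction of $g$ to $U$ is then multiplication by a scalar $\mu$. So $\mu^{-1/2}g$ belongs to $G$, and the forms $F'$ and $F\circ(\mu^{-1/2}g)$ have the same Hessian along $U$. By Euler's identity this Hessian determines $(M,A,B)$, so $s$ and $s'$ lie in the same orbit.

Thus $\Lambda$ is contained in finitely many orbits of $G$, and we have proved that
\result{fibres}{every fibre of the local period map on $S$ has dimension at most $25$.}
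This is the precise meaning of the second equality in \eqref{seventy}.

\subsection{The monodromy}\label{monodromy}
We again fix $M$ and $A$, and let $B$ vary subject to $s\in S$. The fundamental group of this space of $B$ maps onto $\pi_1(\IC^{30}\setminus\cD)$. By \eqref{lefschetz} and the Picard--Lefschetz formula, it acts on $H^6(W_B,\IC)$ through a group generated by reflections in vanishing cycles, and these cycles form a single orbit. The representation is semisimple~\cite[\S4.2]{HodgeII}, so it is the direct sum of the invariant classes and the span $E$ of the vanishing cycles.

The space $E$ is irreducible. For an invariant subspace of $E$ either contains a vanishing cycle, and then contains them all, or else is orthogonal to every vanishing cycle, and then consists of invariant classes. A lemma of Deligne~\cite[Lemme 4.4.2$^{\rm s}$]{WeilII} states that, if a group is generated by the reflections in a spanning set of vectors that forms a single orbit, then it is either finite or Zariski dense in the orthogonal group. This applies to the monodromy group on $E$.

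To transfer this to $T$, consider the Leray spectral sequence of $\rho:W_B\to\tZ$. The fibres are quadric fourfolds of corank at most one. Their rational cohomology is spanned by the powers of the hyperplane class together with, for the smooth fibres, the difference of the two families of planes. So the sheaves $R^i\rho_*\IQ$ vanish for odd $i$ and are constant for even $i\ne4$, while $R^4\rho_*\IQ$ is an extension of the anti-invariant part of $\pi_*\IQ$ by a constant sheaf. Since $\tZ$ and $T$ have no odd rational cohomology, the spectral sequence degenerates. The surface $\tZ$ does not move with $B$. Hence $H^6(W_B)$ and $H^2(T)$ have the same nontrivial composition factors, and by semisimplicity
\begin{equation}
H^2(T,\IQ)~=~I\oplus I^\perp~,\qquad I^\perp\otimes\IC~\cong~E~,
\label{split}\end{equation}
where $I$ is the space of invariant classes. The isomorphism respects the quadratic forms up to a factor, as $E$ is irreducible.

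The classes in $I$ are of type $(1,1)$. To see this, note that $\det\Phi$ is of the first degree in $B_{22}$, and that the coefficient of $B_{22}$ is not identically zero, since it contains the term $B_{11}\det M_{xx}$. The equation $z^2=\det\Phi$ can therefore be solved rationally for the coefficient of $x_0^2$ in $B_{22}$. So the total space of the surfaces $T$, as $B$ varies, is a rational variety. By the global invariant cycle theorem~\cite[\S4.1]{HodgeII}, $I$ is the image of the second cohomology of a smooth compactification of this total space, and such a compactification has no holomorphic two-forms.

Now let all of $s$ vary. For very general $s$, the N\'eron--Severi group of $T_s$ is preserved by $\pi_1(S,s)$. Its orthogonal complement defines a polarized variation of Hodge structure $V$ on $S$, and $V^{2,0}=H^{2,0}(T)$ has dimension $70$. At such a point $V$ is contained in $I^\perp$, and it is preserved by the monodromy in $B$, so $V=I^\perp$.

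If the monodromy in $B$ were finite, the theorem of the fixed part would make the periods locally independent of $B$. But $B$ has $30$ parameters, and this contradicts \eqref{fibres}. Therefore
\result{big}{the monodromy group of $V$ is Zariski dense in $O(V)$.}

\section{The members for which $\alpha$ is algebraic}\label{special}
\subsection{The dimension of the Noether--Lefschetz loci}
Let us recall the Ax--Schanuel theorem, in the form that applies to $V$. By \eqref{big}, the algebraic monodromy group, that is, the identity component of the Zariski closure of the monodromy, is $SO(V)$. Let $D$ be the period domain. It is open in the variety $\check D$ of isotropic $70$-planes in $V_\IC$. Let $\mathcal W\subset S\times D$ be the graph of the multivalued period map. A closed irreducible algebraic subvariety of $S$ is called \emph{weakly special} if it is maximal among those with the same algebraic monodromy group. The theorem of Bakker and Tsimerman (\cite[Theorem 1.1]{BT}, see also \cite[\S2]{KU}) is the following.
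\result{AS}{Let $\mathcal Z\subset S\times\check D$ be an algebraic subvariety, and let $\mathcal U$ be an irreducible analytic component of $\mathcal Z\cap\mathcal W$. If $\,\mathrm{codim}\,\mathcal U<\mathrm{codim}\,\mathcal Z+\mathrm{codim}\,\mathcal W$, then the projection of $\mathcal U$ to $S$ lies in a proper weakly special subvariety.}
Here one may first pass to a finite unramified cover of $S$, which makes no difference to what follows.

Let $s\in S$ be a point at which the Mumford--Tate group of $V$ is the generic one. Such points are dense. The derived group of this Mumford--Tate group is $SO(V)$, by \eqref{big}. Suppose that $S'$ is a proper weakly special subvariety through $s$. By a theorem of Andr\'e~\cite[Theorem~1]{Andre}, the algebraic monodromy group of $S'$ is normal in the derived group of its generic Mumford--Tate group, which is again $SO(V)$ because $s\in S'$. It is also connected, and different from $SO(V)$. Since $\dim V\ge140$, it must be trivial. The periods are then locally constant on the smooth part of $S'$, and \eqref{fibres} gives
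\begin{equation}
\dim S'~\le~25~.
\label{weakly}\end{equation}

Choose a nonzero real class $\lambda\in V_s^{1,1}$. There is such a class, since otherwise the period map would be constant, by Griffiths transversality. By the Hodge index theorem, $\lambda^2\ne0$. In a ball $\Omega\subset S$ about $s$, consider the locus
\[
\Omega_\lambda~=~\{\,s'\in\Omega~:~\lambda\perp H^{2,0}(T_{s'})\,\}~.
\]
The isotropic $70$-planes that lie in $\lambda^\perp$ form a subvariety $\check D_\lambda\subset\check D$ of codimension $70$, and $\Omega_\lambda$ is identified with an open subset of $(S\times\check D_\lambda)\cap\mathcal W$. If $\Omega_\lambda$ had a component through $s$ of dimension greater than $95-70=25$, then \eqref{AS} would place this component in a proper weakly special subvariety, contrary to \eqref{weakly}. So
\begin{equation}
\dim_s\Omega_\lambda~\le~25~.
\label{NL}\end{equation}

\subsection{Prescribing the class modulo two}
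From here we follow the argument of Green and Voisin. Let $\cF$ be the total space of the holomorphic vector bundle on $\Omega$ whose fibre at $s'$ is $H^{2,0}(T_{s'})^\perp=H^{2,0}\oplus H^{1,1}$. There is a tautological holomorphic map
\[
\varphi:~\cF\longrightarrow H^2(T,\IC)~,\qquad\text{with}\qquad\dim\cF~=~95+b_2-70~=~b_2+25~.
\]
The fibre of $\varphi$ over $\lambda$ is $\Omega_\lambda$. By \eqref{NL}, there is a submanifold of $\cF$ of dimension $b_2$, through the point $(s,\lambda)$, on which this point is isolated in its fibre. A holomorphic map between manifolds of the same dimension is open near such a point. So the image of $\varphi$ contains a neighbourhood of $\lambda$. Being invariant under scaling, it contains a nonempty open cone in $H^2(T,\IR)$.

The integral classes that reduce to $\alpha_s$ form a coset of $2H^2(T,\IZ)$, and we saw after \eqref{pg} that this coset is not empty. A translate of a lattice of full rank meets every nonempty open cone. So there is an integral class $\gamma$, reducing to $\alpha_s$, that is orthogonal to $H^{2,0}(T_{s'})$ for some $s'\in\Omega$. Since $\gamma$ is real, it is of type $(1,1)$ on $T_{s'}$. The class $\alpha$ is constant on $\Omega$, so \eqref{criterion} applies to $s'$. The points $s$ were dense in $S$ and the ball was arbitrarily small, whence
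\result{dense}{the set $S_0$ of points $s\in S$ for which $Y_s$ is rational is dense in $\IC^{95}$ for the classical topology.}

\subsection{Return to the quartics}
Consider the forms \eqref{F} with $s\in S_0$ and with $R$ in the open set that \eqref{dominates} provides for this $s$. By \eqref{dense}, they are dense in $\cN$. They remain dense when we discard those that define singular hypersurfaces, since by \eqref{dominant} these lie in a proper algebraic subset. Each of the remaining forms defines a smooth quartic that is dominated by the rational fourfold $Y_s$.

Finally, a dominant morphism of irreducible varieties carries a set that is dense for the classical topology to another such set. By \eqref{dominant}, the translates of our forms by $GL(6)$ are therefore dense in $\cQ$. This proves the Theorem~\eqref{main}.

\section{Appendix}
\subsection{The conditions (ii) and (iii)}\label{appgeneral}
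Assume (i), and let
\[
\Pi~=~\{\,(x,[v])\in Z^\circ\times\IP(U)~:~M_{xx}v=0\,\}~.
\]
We claim that $\dim\Pi\le1$ for general $M$. Suppose first that $v=ax+be_0$. Then
\[
M_{xx}v~=~3a\,\nabla M+b\,\nabla f_3~,
\]
and the first component of this vector is $3af_3$. If the vector vanishes and $a=0$, the cubic is singular. If it vanishes and $a\neq0$, then $f_3=f_4=0$ and $(3ax_0+b)\nabla f_3+3a\nabla f_4=0$. Both cases are excluded by (i).

So we need only consider the pairs $(x,[v])$ for which $e_0,x,v$ are independent, and these form a variety of dimension six. A linear transformation that fixes $e_0$ preserves the space of monoids, so we may take $x=e_1$ and $v=e_2$. The conditions $M(x)=0$ and $M_{xx}v=0$ then say that the coefficients of
\[
x_1^4~,\qquad x_0x_1^2x_2~,\qquad x_1^3x_2~,\qquad x_1^2x_2^2~,\qquad x_1^2x_2x_3
\]
vanish. These are five independent conditions on $M$, which proves the claim. In particular $\det M_{xx}$ does not vanish identically on $Z$. At each point of $\Pi$, the equation $A_x^Tv=0$ imposes two independent conditions on $A$, so for general $A$ it holds at no point of $\Pi$. This gives (ii).

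The condition (iii) is open among the pairs $(M,A)$ that satisfy (i), so one example suffices. Take
\[
f_3=x_1^3+x_2^3+x_3^3~,\qquad A_1=x_0^3~,\qquad A_2=x_0^2x_1~.
\]
The columns of $A_x(p)$ are then $3e_0$ and $e_1$. By \eqref{Psi}, the restriction of $\det\Psi$ to $C$ is a nonzero multiple of the minor of $\partial^2f_3(\xi)$ formed from the rows and columns $2$ and $3$. This minor is $36\,\xi_2\xi_3$, which cuts the Fermat cubic in six distinct points.

\subsection{The condition (v)}\label{appsym}
The equations in (v) are linear in $j$, and the inclusion is always a solution. The condition is therefore open on $\IC^{95}$, and again one example suffices. It need not satisfy the other conditions. We take
\[
F~=~x_0x_1x_2x_3+\beta(x,x)\,(y_1^2+y_2^2)~,
\]
with $\beta$ a nondegenerate symmetric form on $U$.

Let $\nu$ be one of the two $y$-components of $j$. Taking for $u$ the corresponding basis vector of $\IC^2$, we obtain $\beta(a,b)\,\nu(c)=\beta(a,c)\,\nu(b)$ for all $a,b,c$. So $\nu(c)\,b=\nu(b)\,c$, and $\nu=0$. Thus $j$ maps $U$ to itself.

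Now take $u\in U$. The expression $M(a,b,jc,u)$ is symmetric in $a,b,u$, and also in $a,b,c$, and so in all four arguments. Hence the matrix $M_{xx}\,j$ is symmetric for all $x$. For $M=x_0x_1x_2x_3$, the matrices $M_{xx}$ span the space of symmetric matrices with zero diagonal. So $(E_{ik}+E_{ki})\,j$ is symmetric for all $i\ne k$, where the $E_{ik}$ are the elementary matrices. This says that $j_{ii}=j_{kk}$, and that $j_{il}=0$ for $l\ne i,k$. On varying $i$ and $k$ we see that $j$ is a scalar.

\subsection{The first cohomology of $T$}\label{apph1}
We include the standard argument for the vanishing of $H^1(T,\IZ/2\IZ)$. Let $\iota$ be the covering involution of $T$, and $\Delta_T$ its curve of fixed points. This curve is ample, so by the Lefschetz hyperplane theorem $H^1(T,\IZ/2\IZ)$ injects into $H^1(\Delta_T,\IZ/2\IZ)$. In particular $\iota$ acts trivially on $H^1(T,\IZ/2\IZ)$.

Suppose that $T'\to T$ is a connected unramified double cover. By what we have just said, the preimage of $\Delta_T$ is connected, and $\iota$ lifts to $T'$. One of the two lifts, say $\iota'$, fixes a point of this preimage. It then fixes the whole preimage, and has order two. The quotient $T'/\iota'$ is a connected unramified double cover of $\tZ$, which is impossible, since $\tZ$ is rational.

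\end{document}
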